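# Outer automorphisms of simple Lie algebras and rigidity of the Casimir elements

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which transformations of the Casimir elements of a complex simple Lie algebra can be produced by a birational change of generators preserving the commutation relations or the Lie–Poisson bracket. For $sl(N)$ every birational transformation occurs. For every other simple Lie algebra only the symmetries of the Dynkin diagram occur. The proof recovers the periods of a generic coadjoint orbit from its Poisson field of rational functions.

## 1. Introduction

The subject of this paper is changes of generators that keep the commutation relations but move the Casimir elements. The basic example is

$$s_3\to s_3,\qquad s_+\to s_+,\qquad s_-\to s_-+f s_+^{-1}, \tag{1.1}$$

which adds the constant $f$ to the Casimir element of $sl(2)$. Tsiganov [1] modelled on it a construction of dynamical $r$-matrices and separable systems. He gave an analogue for $sl(3)$ and left open the description of such outer automorphisms for general simple Lie algebras.

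Whatever denominators it uses, such a map is an automorphism of the skew field $D(\mathfrak g)=\operatorname{Frac}U(\mathfrak g)$ or, classically, of the Poisson field $\mathbb C(\mathfrak g^*)$. In both cases the centre is the field $K=\mathbb C(\mathfrak h^*)^W$ generated by the Casimir elements.

**Theorem 1.** *Let $\mathfrak g$ be a complex simple Lie algebra. The $\mathbb C$-automorphisms of $K$ that extend to automorphisms of $D(\mathfrak g)$ are the same as those that extend to Poisson automorphisms of $\mathbb C(\mathfrak g^*)$.*

*(a) If $\mathfrak g=sl(N)$, every automorphism of $K$ extends.*

*(b) Otherwise, exactly the automorphisms induced by symmetries of the Dynkin diagram extend.*

Thus (1.1) has no counterpart outside type $A$. In types $B$, $C$, $E_7$, $E_8$, $F_4$ and $G_2$, every automorphism fixes every Casimir element.

Part (a) goes back to Gelfand and Kirillov [2], and the new statement is (b). Polo [3] obtained its conclusion for automorphisms of $U(\mathfrak g)$ itself, where no denominators occur. Premet [4], using [5], showed that $D(\mathfrak g)$ is not a Weyl skew field outside types $A$, $C$ and $G_2$. Gavrish [6] recently extended this to all types other than $A$ and to the Poisson case. These negative results follow from (b), since every automorphism of the centre of a Weyl field extends. They do not by themselves exclude any particular automorphism.

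We use Poisson valuations [7], Brauer classes as birational invariants, and the Galois action on the Picard lattice of a surface [8]. The reduction to the subdiagrams $B_2$, $G_2$, $D_4$, and a degeneration isolating a rank-two bracket, also appear in [6], where they serve a different obstruction. The passage to the quantum case follows the reduction modulo large primes of [4, 9, 10].

## 2. Outer automorphisms and periods of coadjoint orbits

For $sl(N)$, the entries of a traceless matrix $x$ outside its last column span a Lie subalgebra of linear functions. The coefficients of the characteristic polynomial are affine functions of $x_{1N},\dots,x_{N-1,N}$. The determinant of this system is nonzero, as one sees at a companion matrix. Hence the Casimirs can replace these entries as coordinates, and any automorphism of $K$ extends by fixing the other columns. For $D(sl(N))$, part (a) follows from [2].

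Now let $k\supset\overline{\mathbb Q}$ be a field and $\mathfrak g$ a split semisimple Lie algebra, with adjoint group $G$ and coroot lattice $Q^\vee$. Identify $\mathfrak g^*$ with $\mathfrak g$ by a rational invariant form.

Let $\lambda\in\mathfrak h(\bar k)$ be regular, with all its Galois conjugates in $W\lambda$. Its orbit $X=X_\lambda$ is defined over $k$, and the Galois group of $k(\lambda)/k$ is a subgroup $\Gamma_\lambda\subset W$. We call $\lambda$ *elliptic* if $\Gamma_\lambda$ fixes no nonzero vector of $\mathfrak h_{\mathbb Q}$. In that case the centralizer of a rational point of $X$ is an anisotropic torus, so the point lies in no proper rational parabolic subalgebra.

The symplectic form of $X$ satisfies

$$\omega(\zeta,[\xi,x])=-\langle\zeta,\xi\rangle,\qquad \omega_{x}=\omega_y-d\langle y,g^{-1}dg\rangle\quad\text{for }x=gyg^{-1}. \tag{2.1}$$

Over $\mathbb C$ its periods on $H_2(X,\mathbb Z)=Q^\vee$ form the group $2\pi i\,\Pi(\lambda)$, where

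$$\Pi(\lambda)=\{\langle\lambda,\eta\rangle:\eta\in Q^\vee\}\subset\bar k .$$

Write $X\sim X'$ if $X\times\mathbb A^{2r}$ and $X'\times\mathbb A^{2r'}$ are birationally symplectomorphic over $k$ for some $r,r'$.

**Theorem 2.** *Let $\mathfrak g$ be simple and not of type $A$, and let $\Gamma_\lambda=W$. Let $X'_{\lambda'}$ be a regular semisimple orbit, defined over $k$, of any split semisimple Lie algebra $\mathfrak g'$. If $X_\lambda\sim X'_{\lambda'}$, then*

$$\Pi(\lambda)\subset\Pi(\lambda').$$

*If moreover $\mathfrak g'=\mathfrak g$ and $\Gamma_{\lambda'}=W$, then $\lambda'=A\lambda$ for an automorphism $A$ of the root system.*

The second assertion follows from the first. The map $Q^\vee\to\Pi(\lambda)$ is injective, because its kernel is $W$-stable. By symmetry $\Pi(\lambda)=\Pi(\lambda')$, so $\lambda'=A\lambda$ with $A^t\in GL(Q^\vee)$. Applying the Galois group shows that $A$ normalizes $W$. Hence $A^t$ permutes the lines spanned by coroots. It therefore permutes the coroots, which are the primitive vectors on these lines.

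The Poisson half of Theorem 1(b) is the case $k=K$ with $\lambda$ the generic point. Indeed $\mathbb C(\mathfrak g^*)=K(X_\lambda)$. An automorphism acting on the Casimirs by $C(\lambda)\mapsto C(\lambda')$ is a birational symplectomorphism $X_\lambda\dashrightarrow X_{\lambda'}$. Conversely, diagram symmetries lift to automorphisms of $\mathfrak g$.

We next simplify the first assertion. Suppose $\Gamma_\lambda$ lies in the Weyl group of a Levi subalgebra $\mathfrak l$, with opposite nilradicals $\mathfrak u^\pm$. Let $X_{\mathfrak l}$ be the orbit of $\lambda$ in $\mathfrak l$. The map

$$(u,z,n)\mapsto u(z+n)u^{-1},\qquad u\in\exp\mathfrak u^-,\quad z\in X_{\mathfrak l},\quad n\in\mathfrak u^+,$$

is an open embedding into $X$. By (2.1) it identifies an open set with $X_{\mathfrak l}\times T^*\mathfrak u^-$. So $X\sim X_{\mathfrak l}$, and the period group of $X_{\mathfrak l}$ is contained in $\Pi(\lambda)$.

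Outside type $A$, the algebra $\mathfrak g$ has a Levi subalgebra of type $B_2$, $G_2$ or $D_4$ containing roots of every length. Its longest Weyl element $w$ acts as $-1$ on its roots. Since $\Pi(\lambda')$ is Galois stable and $\Gamma_\lambda=W$, it suffices to show that $\Pi(\lambda')$ contains the periods of this subalgebra.

Replace $k$ by $k(\lambda)^w$ and apply the Levi reduction on both sides. We arrive at the following setting.

**(H)** $\mathfrak g$ has type $B_2$, $G_2$ or $D_4$. We have $k(\lambda)=k(\sqrt c)$, and its nontrivial automorphism $\sigma$ sends $\lambda$ to $-\lambda$. The element $\lambda'$ is elliptic, and

$$F=k(X\times\mathbb A^{2r})=k(X'\times\mathbb A^{2r'})$$

as Poisson fields, with $r,r'\ge1$.

We may also assume $k$ finitely generated over $\overline{\mathbb Q}$, so that the fields used to compute periods embed in $\mathbb C$.

## 3. Logarithmic forms and a Brauer class

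Let $X$ be either of the two orbits and $x\in X(F)$ its generic point. Let $v$ be a divisorial valuation of $F/k$, with completion $\kappa((q))$. Put $E=\kappa((q^{1/m}))$ for a sufficiently divisible $m$. Its valuation ring is $\mathcal O$, and a bar denotes reduction to $\kappa$.

Let $\Omega$ be the $\mathcal O$-lattice of 1-forms spanned by all $df/f$. It has a basis $dq/q,df_1,df_2,\dots$, where the $\bar f_i$ form a transcendence basis of $\kappa$. The reduced coefficient of $dq/q$ is denoted by $\operatorname{res}$. Derivations in the dual lattice are called logarithmic, and they act on $\kappa$. The Poisson pairing of 1-forms is denoted by $\pi$.

A *frame* is a presentation

$$x=gyg^{-1},\qquad g=uq^{-\nu},\qquad u\in G(\mathcal O),\quad y\in X(\mathcal O), \tag{3.1}$$

with $\nu$ a dominant rational cocharacter.

Frames exist by Bruhat–Tits theory [11]. The centralizer of $x$ splits over the unramified extension $\kappa(\lambda)((q))$, and the Galois group fixes a rational point of its apartment. This point belongs to the building over $\kappa((q))$, so it shares an apartment with the origin $o$. It therefore equals $uq^{-\nu}o$ with $u\in G(\kappa[[q]])$, which gives (3.1). Conversely, every frame gives such a fixed point.

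If $\lambda$ is elliptic over $\kappa$, the fixed point is unique. Then $\nu$ is unique, and $\bar y$ is unique up to the parabolic subgroup with Lie algebra $\mathfrak p$ defined below. If the Galois group acts by $\pm1$, then $2\nu$ is integral.

Let $\mathfrak g_j$ be the eigenspaces of $\operatorname{ad}\nu$, and put

$$\mathfrak p=\mathfrak g_{\le0},\qquad \mathfrak n=\mathfrak g_{<0},\qquad M_0=\bigoplus_j q^j\mathfrak g_j(\mathcal O),\qquad M=M_0\cap\mathfrak g(\mathcal O).$$

The lattice $M$ is a Lie algebra and reduces onto $\mathfrak p$. Let $\mathfrak t$ be the centralizer of $\bar y$, so that $T_{\bar y}X=\mathfrak t^\perp$. Since $\mathfrak p^\perp\cap\mathfrak t=\mathfrak n\cap\mathfrak t=0$, the space $\mathfrak p$ is transversal to $X$ at $\bar y$. Hence

$$M'=M\cap T_yX\quad\text{reduces onto}\quad V=\mathfrak p\cap\mathfrak t^\perp .$$

We also have

$$\theta=g^{-1}dg=\operatorname{Ad}(q^\nu)(u^{-1}du)-\nu\,\frac{dq}q\ \in\ M_0\otimes\Omega. \tag{3.2}$$

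For $\zeta\in M'$, let $\partial_\zeta$ be the derivation with $\partial_\zeta x=g\zeta g^{-1}$ that kills the coordinates of the affine factor. By (2.1) it is the Hamiltonian derivation of the form

$$\eta_\zeta=\omega(\zeta,dy)-\langle\zeta,\theta\rangle .$$

As $M_0$ is self-dual, (3.2) gives

$$\eta_\zeta\in\Omega,\qquad \operatorname{res}\eta_\zeta=\langle\bar\zeta,\nu\rangle,\qquad \pi(\eta_\zeta,\eta_{\zeta'})=\omega(\zeta,\zeta'). \tag{3.3}$$

Now let $X$ be the first orbit in (H). Fix a root $\gamma$ having odd pairing with some simple coroot. The root spaces of $\gamma$ at the points of $X$ form a line bundle $\mathcal L_\gamma$ over $k(\sqrt c)$, which $\sigma$ maps to $\mathcal L_{-\gamma}$. For a local generator $\xi$ of $\mathcal L_\gamma$, the quaternion algebra

$$\mathcal B=\big(c,\ \langle\xi,\sigma\xi\rangle\big)$$

defines a class in $\operatorname{Br}X$. Its values are unchanged by conjugation of the point by $G$, over any field. We use the standard facts on Brauer groups from [12].

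**Lemma 1.** *If the valuation ring of $v$ is closed under the Poisson bracket, then $\mathcal B$ is unramified at $v$.*

*Proof.* If $\sqrt c\in\kappa$, the class splits over the completion. Otherwise $\lambda$ is elliptic over $\kappa$. Take a frame with $u\in G(\kappa[[q]])$. If $\nu$ is integral, then $\mathcal B(x)=\mathcal B(y)$ is unramified. Suppose it is not, and take $m=2$.

Write $\mathfrak g=\mathfrak g^+\oplus\mathfrak g^-$ for the sums of the $\mathfrak g_j$ with integral and non-integral $j$. Then $\bar y\in\mathfrak g^+$, so $\mathfrak t\subset\mathfrak g^+$, and

$$V^-=V\cap\mathfrak g^-=\mathfrak n\cap\mathfrak g^-\ne0 .$$

The form $\omega$ does not vanish on $V^-$. Indeed, $V^-$ is its own orthogonal in $\mathfrak g^-$ for $\langle\,,\rangle$, so otherwise $\operatorname{ad}\bar y$ would preserve it. The connected stabilizer of $V^-$ has full rank, so it would contain the centralizer of $\bar y$. Its character $\det V^-$ is nontrivial on $\nu$, hence on every maximal torus. This contradicts ellipticity.

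Choose $\bar\zeta_1,\bar\zeta_2\in V^-$ with $\omega(\bar\zeta_1,\bar\zeta_2)\neq0$. By averaging, lift them to $M'$ so that $g\zeta_ig^{-1}$ is odd under $q^{1/2}\mapsto-q^{1/2}$. Then $\eta_{\zeta_i}$ is odd, so $\eta_i=q^{-1/2}\eta_{\zeta_i}$ lies in $\Omega$.

There is also $\zeta_0\in M'$ with $\langle\bar\zeta_0,\nu\rangle\ne0$. Otherwise $\nu\in V^\perp=\mathfrak n+\mathfrak t$. Then $\mathfrak t$ contains an element of $\nu+\mathfrak n$, which is a rational conjugate of $\nu$. This again contradicts ellipticity.

By hypothesis $q\pi$ is integral on $\Omega$, with reduction of the form $\operatorname{res}\wedge\ell$. By (3.3) this reduction is nondegenerate on the span of $\eta_1,\eta_2$, and $\eta_{\zeta_0}$ is orthogonal to both. A form of rank two must then have $\eta_{\zeta_0}$ in its kernel. This forces $\operatorname{res}\eta_{\zeta_0}=0$, a contradiction. ∎

**Lemma 2.** *In $\operatorname{Br}F$ we have $\mathcal B=\mathcal B'(x')$, where $\mathcal B'\in\operatorname{Br}X'$ is constant on the $G'(k')$-orbits in $X'(k')$ for every field $k'\supset k$.*

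*Proof.* By Lemma 1, $\mathcal B$ is unramified along all divisors of $X'\times\mathbb A^{2r'}$. By purity and homotopy invariance it comes from a class $\mathcal B'$ on $X'$.

Let $(s,p)$ be a canonical pair on $\mathbb A^{2r'}$ and $\mu$ a cocharacter of $G'$. By (2.1),

$$(x',s,p)\mapsto\big(s^\mu x's^{-\mu},\ s,\ p+\langle x',\mu\rangle/s\big)$$

is a Poisson automorphism of $F$. The transform of $\mathcal B$ also satisfies Lemma 1, so it too comes from $X'$. Hence $\mathcal B'(s^\mu x's^{-\mu})$ is independent of $s$.

Invariance under the root subgroups follows from $\operatorname{Br}(X'\times\mathbb A^1)=\operatorname{Br}X'$. These subgroups and the split torus generate $G'(k')$. ∎

## 4. Brackets of rank two and Slodowy slices

In this section $X$ is again either orbit.

For a simple root $\alpha$, let $\rho$ be the cocharacter on which $\alpha$ is $0$ and the other simple roots are $1$. Let $\mathfrak g(j)$ be its grading. Let $L$ and $N_\alpha$ be the connected subgroups with Lie algebras $\mathfrak g(0)$ and $\mathfrak g(<0)$.

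The space $\mathfrak g(1)$ is the sum, over the simple roots $\beta\neq\alpha$, of spaces of binary forms of degree $-\langle\beta,\alpha^\vee\rangle$. Let $\psi\in\mathfrak g(1)$ have all components $\psi_\beta$ nonzero. Their product $\Psi$ is a binary form of degree at most $3$. The group $N_\alpha$ acts freely on $X$, and the Hamiltonian reduction

$$\Sigma_\psi=\big(X\cap(\psi+\mathfrak g(\le0))\big)/N_\alpha$$

is a symplectic surface. We need it only birationally.

Call $\psi$ *subregular* if $\Psi$ is squarefree and $\alpha$ is a trivalent vertex or the short end of a multiple bond. Then $\psi$ is a subregular nilpotent in one simple factor and regular in the others. It belongs to an $sl(2)$-triple $(\psi,2\rho,\psi^-)$, and by [13] the surface $\Sigma_\psi$ is the Slodowy slice

$$S_\psi=X\cap(\psi+\mathfrak g^{\psi^-}).$$

If $\psi$ is not subregular, then $\Psi$ has at most two distinct roots, and they are rational.

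Suppose now that $v$ satisfies

$$\pi(\Omega,\Omega)\subset\mathcal O,\qquad \operatorname{rank}\bar\pi\le2,\qquad dq/q\in\ker\bar\pi. \tag{4.1}$$

Then $\kappa$ is a Poisson field. Its centre $\kappa_0$ is algebraically closed in $\kappa$.

**Proposition 3.** *Assume (4.1), and let $\lambda$ be elliptic over $\kappa$. Then one of the following holds.*

*(i) The point $x$ is $G(E)$-conjugate to a point of $X(k)$.*

*(ii) There are a simple root $\alpha$ and a frame such that $\mathfrak p\subset\mathfrak g(\le0)$, $\bar y\in\psi+\mathfrak g(\le0)$ with $\psi$ defined over $\kappa_0$, and $\kappa=\kappa_0(\Sigma_\psi)$ as Poisson fields. If $\psi$ is not subregular, then $\Sigma_\psi$ is birational over $\kappa_0$ to the product of a curve and $\mathbb P^1$.*

If the reduction is reducible, $\Sigma_\psi$ means its component through $\bar y$.

*Proof. Step 1: the position of $\bar y$.* The $\omega$-orthogonal of $V$ is $[\mathfrak n,\bar y]$. So the kernel of $\omega|_V$ is isomorphic to that of the form $b=\langle\bar y,[\,\cdot\,,\cdot\,]\rangle$ on $\mathfrak n$. With (3.3) this gives

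$$(\dim\mathfrak g_0-\operatorname{rank}\mathfrak g)+\operatorname{rank}b=\operatorname{rank}\omega|_V\le2 .$$

If the rank is $0$, then $\mathfrak p$ is a Borel subalgebra and $\bar y$ has no components of height greater than $1$. Its simple components are nonzero by ellipticity. So $\bar y$ is $G(\kappa)$-conjugate to the point of $X(k)$ on the Kostant section, and Hensel's lemma gives (i).

If the rank is $2$, there are two cases:

- (I) $\mathfrak p=\mathfrak g(\le0)$ for some $\alpha$, and $b=0$;
- (II) $\mathfrak p$ is a Borel subalgebra, and $b$ has rank $2$.

In case (I), $\bar y\in\mathfrak g(\le1)$. We claim that the same holds in case (II) for some $\alpha$.

Choose a polarization of $b$, that is, an isotropic subalgebra $\mathfrak a\subset\mathfrak n$ of codimension one. It contains $[\mathfrak n,\mathfrak n]$. Let $I$ be the set of simple roots $\alpha$ with $e_{-\alpha}\notin\mathfrak a$. If $I=\{\alpha\}$, then $\mathfrak a=\mathfrak g(<0)$ and the claim follows.

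Otherwise there are $\alpha,\alpha'\in I$ such that $\operatorname{ad}e_{-\alpha}\operatorname{ad}e_{-\alpha'}$ kills all $e_{-\beta}$ with $\beta$ simple. To see this, take $\alpha=\alpha'$ if some element of $I$ is not the short end of a multiple bond. If all are, take two from different simple factors.

On $\mathfrak a/[\mathfrak a,\mathfrak a]$ these two root vectors act by proportional operators, and this space is generated under them by its part of height one. So their product vanishes on it, and $[\mathfrak n,[\mathfrak n,\mathfrak n]]\subset[\mathfrak a,\mathfrak a]$. Thus $\bar y$ has no components of height greater than $2$, and $b$ is supported on edges of the Dynkin diagram.

Two disjoint edges would give $b$ rank at least $4$, because the diagram has no cycles. Hence these edges have a common vertex, which we take as $\alpha$. This proves the claim.

Let $\psi$ be the $\mathfrak g(1)$-component of $\bar y$. All $\psi_\beta$ are nonzero by ellipticity. In case (II), $[e_{-\alpha},\psi]\ne0$.

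*Step 2: adjusting the frame.* By (3.3) and (4.1), the $\partial_\zeta$ are logarithmic and $\overline{\partial_\zeta q/q}=0$. Their reductions span the two-dimensional image of $\bar\pi$, so their field of constants is $\kappa_0$. Put $\theta_\zeta=\theta(\partial_\zeta)\in M_0$. Then

$$\partial_\zeta y+[\theta_\zeta,y]=\zeta. \tag{4.2}$$

If $\theta_\zeta$ were not integral, its leading coefficient would be a nonzero element of $\mathfrak n\cap\mathfrak t$. So $\theta_\zeta\in M$.

By (3.2), $\bar u^{-1}\partial_\zeta\bar u\in\mathfrak g_{\ge0}$. Thus the coset of $\bar u$ modulo the parabolic subgroup with Lie algebra $\mathfrak g_{\geq 0}$ is defined over $\kappa_0$. Multiplying $u$ on the right by an element of that subgroup gives a frame with $\bar u\in G(\kappa_0)$. For this frame (3.2) shows that $\bar\theta_\zeta\in\mathfrak n$.

In case (I), equation (4.2) now gives $\partial_\zeta\psi=0$.

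In case (II) it gives $\partial_\zeta\psi=-c_\zeta[e_{-\alpha},\psi]$, where $c_\zeta$ is the $e_{-\alpha}$-coefficient of $\bar\theta_\zeta$. Choose a linear function $\ell$ over $\mathbb Q$ such that $\ell(\exp(t\operatorname{ad}e_{-\alpha})\psi)$ has degree exactly one in $t$. Replacing $g$ by $g\exp(te_{-\alpha})$ with $t\in\mathcal O$ keeps $\bar u$ and lets us arrange $\ell(\psi)=0$. Differentiating this equation gives $c_\zeta=0$.

In both cases, therefore,

$$\psi\in\mathfrak g(1)(\kappa_0),\qquad \bar\theta_\zeta\in\mathfrak g(<0). \tag{4.3}$$

*Step 3: the map to $\Sigma_\psi$.* The component of $X\cap(\psi+\mathfrak g(\le0))$ through $\bar y$ is smooth and has a $\kappa$-point, so it is geometrically irreducible over $\kappa_0$. Let $R=\kappa_0(\Sigma_\psi)$ be its field of $N_\alpha$-invariant rational functions.

By (4.2) and (4.3), $\partial_\zeta\bar y\equiv\bar\zeta$ modulo the tangent space of the $N_\alpha$-orbit. Since $\omega|_V$ has rank $2$, the point $\bar y$ maps to the generic point of $\Sigma_\psi$. By (3.3), evaluation at $\bar y$ is a Poisson embedding $R\to\kappa$.

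*Step 4: this embedding is onto.* Consider the $\mathcal O$-scheme

$$Z=\{\xi\in M:\ y+\xi\in X\}.$$

It is smooth along $\xi=0$, with tangent module $M'$. Extend $\partial_\zeta$ to a derivation $\nabla_\zeta$ of its coordinate ring by requiring $g(y+\xi)g^{-1}$ to be constant. By (4.2),

$$\nabla_\zeta\xi=-\zeta-[\theta_\zeta,\xi]. \tag{4.4}$$

This is defined over $\mathcal O$, because $\zeta,\theta_\zeta\in M$. Let $\bar Z$ be the component of the special fibre through the origin.

A nonzero function on $\bar Z$ that is regular at the origin and killed by all $\nabla_\zeta$ cannot vanish there. Indeed, by (4.4) all partial derivatives of its lowest Taylor term are zero.

Take a nonzero polynomial $f$ on the product of $X$ and its affine factor, and substitute $g(y+\xi)g^{-1}$ for $x$. Divide by the power of $q$ that makes the result integral, with nonzero reduction on $\bar Z$. This reduction is killed by all $\nabla_\zeta$. Its value at the origin is therefore nonzero, and so it is the leading coefficient of $f$ at $v$. Such leading coefficients generate $\kappa$.

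It remains to show that every $\nabla$-constant in $\kappa(\bar Z)$ comes from $R$. By (4.3), the functions from $R$, evaluated at the reduction of $y+\xi$, are constants.

The generic fibre of $\bar Z\to(\Sigma_\psi)_\kappa$ is geometrically irreducible. Up to an affine-space factor it is an $N_\alpha$-orbit in case (I). In case (II) it is an orbit of the kernel of the nontrivial character by which $N_\alpha$ translates the $e_\alpha$-coordinate. Hence $\kappa(\Sigma_\psi)$ is algebraically closed in $\kappa(\bar Z)$.

Those $\nabla_\zeta$ that vanish on $\kappa$ span a subspace of codimension at most $2$ in the tangent space at the origin, by (4.4). So every constant is algebraic over $\kappa(\Sigma_\psi)$ and therefore belongs to it. Constants are linearly disjoint from $\kappa$ over $\kappa_0$. The constants in $\kappa(\Sigma_\psi)=\operatorname{Frac}(\kappa\otimes_{\kappa_0}R)$ are thus exactly $R$. Evaluating at the origin gives $\kappa=R$.

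*Step 5: the ruled case.* If $\psi$ is not subregular, a split maximal torus of $L$ fixes the roots of $\Psi$. It scales the $\operatorname{rank}\mathfrak g-1$ components $\psi_\beta$, so some subgroup $\mathbb G_m$ fixes $\psi$.

This subgroup acts nontrivially on $\Sigma_\psi$. Otherwise the stabilizer of $\bar y$ in $\mathbb G_m\ltimes N_\alpha$ would be a split torus, contrary to ellipticity. Hence $\Sigma_\psi$ is birational to the product of a curve and $\mathbb P^1$. ∎

## 5. Recovery of the periods

We use the following facts of the Brieskorn–Slodowy theory [14]. A subregular slice $S=S_\psi$ is a smoothing of a Kleinian singularity and is simply connected. The group $H_2(S,\mathbb Z)$ is a negative definite root lattice, of type $A_3$, $D_4$, $D_4$ for $\mathfrak g=B_2,G_2,D_4$ respectively. The map $H_2(S)\to H_2(X)=Q^\vee$ sends its simple roots onto the simple coroots.

The monodromy in $\lambda$ acts through $W$, embedded by folding in the Weyl group of this lattice. For $B_2$ and $G_2$, the monodromy in $\psi$ acts by the diagram symmetries that correspond to permutations of the roots of $\Psi$. Since $k\supset\overline{\mathbb Q}$, this also describes the Galois action.

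Compactify a subregular slice $S$ in the weighted projective space given by the contracting action on $\psi+\mathfrak g^{\psi^-}$. Let $\bar S$ be the minimal resolution of this normal surface. The form $\omega$ has positive weight, so it has a pole along the curve at infinity. The discrepancies of a minimal resolution are nonpositive. Hence

$$\omega\text{ has a pole along every component of }B=\bar S\setminus S. \tag{5.1}$$

In particular $\bar S$ is rational, and $H_2(S)$ embeds in $\operatorname{Pic}\bar S=H_2(\bar S)$. The exact sequence

$$0=H^1(\bar S)\to H^1(B)\to H_2(S)\to H^2(\bar S)$$

shows that $H^1(B)=0$.

Return to (H), and choose a subregular $\psi$ over $k$ for the first orbit. For $G_2$ and $D_4$, take the roots of $\Psi$ rational. For $B_2$, take them conjugate over $k(\sqrt c)$.

Then $\sigma$ acts on $H_2(S)$ by $-1$. For $G_2$ and $D_4$ this is the longest element of $W(D_4)$. For $B_2$ it is the longest element of $W(A_3)$ composed with the diagram symmetry.

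The Hochschild–Serre map sends $\mathcal B|_S$ to the class of $\mathcal L_\gamma$ in

$$H^1(\langle\sigma\rangle,\operatorname{Pic}S_{\bar k})=\operatorname{Pic}S_{\bar k}/2 .$$

This class is nonzero, because $\mathcal L_\gamma$ has odd degree on a simple root. Therefore

$$\mathcal B|_{k(S)}\text{ does not come from }\operatorname{Br}k. \tag{5.2}$$

We now construct a valuation. Let $(u,y,z)$ be the generic point of $G\times S\times\mathbb A^{2r-1}$, and let $\kappa^\sharp$ be its field. Embed $F$ in $\kappa^\sharp((q))$ by setting

$$x=uq^{-\rho}\,y\,q^{\rho}u^{-1} \tag{5.3}$$

and sending the point of $\mathbb A^{2r}$ to $q^{-1}(1,z)$.

The $q$-adic valuation restricts to a divisorial valuation $v$ of $F$, with uniformizer $q\in F$ and residue field $\kappa\subset\kappa^\sharp$. Since $k$ is algebraically closed in $\kappa^\sharp$, both $\lambda$ and $\lambda'$ remain elliptic.

To verify (4.1), extend scalars to $\kappa^\sharp[[q]]$. Logarithmic derivations of $\kappa^\sharp((q))$ restrict to logarithmic derivations of $F$. Varying $u$, $y$, $z$ and $q$, we find that in the frame (5.3) the latter contain the lattice

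$$[\,M_0\cap[\mathfrak g,\psi^-],\ y\,]\ \oplus\ T_yS\ \oplus\ q^{-1}\kappa^\sharp[[q]]^{2r}.$$

By (2.1) the three summands are $\omega$-orthogonal. On them $\omega$ is a unimodular form multiplied by $q^{-1}$, $1$ and $q^{-2}$ respectively. For the first summand this follows from

$$q^{-\rho}yq^\rho=q^{-1}(\psi+O(q)).$$

Hence $\pi$ is integral, and its reduction is tangent to $S$. This proves (4.1).

We have $\mathcal B(x)=\mathcal B(y)$, and $\kappa^\sharp$ is purely transcendental over $k(S)$. By (5.2), $\mathcal B$ does not come from $\operatorname{Br}k$ even over $\kappa^\sharp((q^{1/m}))$. Alternative (i) of Proposition 3 is therefore impossible for $X$ and, by Lemma 2, also for $X'$.

So (ii) holds for both orbits, with the same fields $\kappa\supset\kappa_0$. For $X$, the uniqueness of frames and (5.3) identify the resulting surface with $S$ over $\kappa^\sharp$. We obtain a birational symplectomorphism over $\kappa^\sharp$,

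$$S\dashrightarrow\Sigma',$$

where $\Sigma'$ is either ruled or a subregular slice $S'\subset X'$.

Let $\bar\Sigma'$ be $C\times\mathbb P^1$, with $C$ a smooth conic, in the first case, and $\bar S'$ in the second. Let $Y$ be a common resolution of $\bar S$ and $\bar\Sigma'$. Extend $\sigma$ to an element of the absolute Galois group of $\kappa^\sharp$.

Geometrically, $\operatorname{Pic}Y$ is the orthogonal sum of $\operatorname{Pic}\bar\Sigma'$ and a lattice with an orthogonal basis of $(-1)$-classes permuted by $\sigma$. Each orbit of even length $2j$ in this basis contributes one generator of $\ker(1+\sigma)$, namely its alternating sum. Thus

$$\ker(1+\sigma)|_{\operatorname{Pic}Y}=\ker(1+\sigma)|_{\operatorname{Pic}\bar\Sigma'}\ \oplus\ \bigoplus_i\langle-2j_i\rangle . \tag{5.4}$$

This lattice is negative definite by the Hodge index theorem.

Let $\delta$ be a simple root of $H_2(S)$, pulled back to $Y$. It lies in (5.4) and has square $-2$. So it either belongs to the first summand or generates a summand $\langle-2\rangle$. The second option is impossible, because $\delta$ has intersection number $1$ with an adjacent simple root. Hence $\delta$ is the pullback of a class $\delta'$ on $\bar\Sigma'$.

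The Galois group acts trivially on $\operatorname{Pic}(C\times\mathbb P^1)$, so the ruled case is excluded, and $\Sigma'=S'$.

Let $P\subset Y$ be the polar curve of $\omega$. It lies over $B$, so $\delta$ is orthogonal to its components and $H^1(P)=0$. By (5.1) applied to $S'$, the class $\delta'$ is orthogonal to the boundary of $S'$. It is therefore represented by a cycle in $S'$.

Move the cycles representing $\delta$ and $\delta'$ off the blown-up points. They then lie in $Y\setminus P$ and are homologous in $Y$. They are also homologous in $Y\setminus P$, since $H_3(Y,Y\setminus P)=H^1(P)=0$. Consequently

$$\int_\delta\omega=\int_{\delta'}\omega'\in2\pi i\,\Pi(\lambda').$$

The left sides generate $2\pi i\,\Pi(\lambda)$. This proves Theorem 2. ∎

## 6. The quantum case

Let $\mathfrak g$ be simple and not of type $A$, and let $\varphi$ be an automorphism of $D(\mathfrak g)$ inducing $\tau$ on $K$. Suppose that $\tau$ is not induced by an automorphism of the root system.

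Choose a basis $x_i$ of $\mathfrak g_{\mathbb Q}$ consisting of nilpotent elements, and write

$$\varphi(x_i)=a_ib^{-1},\qquad \varphi^{-1}(x_i)=a_i'b'^{-1},$$

where $a_i,b,a_i',b'\in U(\mathfrak g)$ have degree at most $m$.

These data are defined over a finitely generated field. By Cassels' theorem [15], for infinitely many $p$ this field embeds in $\mathbb Q_p$ so that a prescribed finite set of nonzero elements become units.

The $p$-adic valuation of PBW coefficients extends to the skew field over $\mathbb Q_p$. Its residue skew field is $D_p=\operatorname{Frac}U_p$, where $U_p=U(\mathfrak g_{\mathbb F_p})$. We require the following to be units:

- the elements $a_i,b,a_i',b'$ and $\varphi(b')$;
- the nonzero coefficients of $\tau^{\pm1}$;
- for each automorphism $A$ of the root system, one nonzero difference $\tau(C)-A(C)$, with $C$ a Casimir generator.

Then $\varphi$ induces a homomorphism $U_p\to D_p$. Its image generates $D_p$, because $x_i=\varphi(a_i')\varphi(b')^{-1}$. It is injective, since a nonzero kernel would meet the centre and lower its transcendence degree.

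So $\varphi$ preserves the valuation and induces an automorphism $\varphi_p$ of $D_p$. This automorphism preserves the bracket $p^{-1}[\,\cdot\,,\cdot\,]$ on the centre. Now extend scalars to $\overline{\mathbb F}_p$.

For large $p$ we use three known properties of the centre $Z_p$ of $U_p$.

1. By Veldkamp's theorem [16], $Z_p$ is generated by the $x_i^p$ and the Casimir elements, compatibly with the PBW filtration. Its fraction field is $K_p(X_{\lambda^p-\lambda})$. Here $K_p=\overline{\mathbb F}_p(\mathfrak h^*)^W$, the point $\lambda$ is generic, the $x_i^p$ are the coordinates on the orbit, and the $p$-th power of $\lambda$ is taken in rational coordinates.
2. The bracket on $Z_p$ is minus the Lie–Poisson bracket (Kac–Radul; see [10, Lemma 1]).
3. The ring $Z_p$ is a unique factorization domain [17].

Let $\lambda'$ be a point over the transformed values of the Casimirs. Then $\varphi_p$ gives a birational symplectomorphism over $K_p$,

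$$X_{\lambda^p-\lambda}\dashrightarrow X_{\lambda'^p-\lambda'}. \tag{6.1}$$

We claim that its degree is bounded independently of $p$. The algebra $D_p$ has degree $p^n$ over its centre, where $n$ is the number of positive roots. Taking reduced norms of the central element $z_i=\varphi_p(x_i^p)=(a_ib^{-1})^p$ gives

$$z_i^{\,p^{n-1}}=\operatorname{Nrd}a_i/\operatorname{Nrd}b .$$

Both norms lie in $Z_p$. They have PBW degree at most $p^nm$, because a reduced norm is a product of $p^n$ conjugates.

By unique factorization, the numerator and denominator of $z_i$ in lowest terms have PBW degree at most $pm$. By property 1 they are polynomials of degree at most $m$ in the $x_j^p$ over $K_p$. The same holds for the inverse map.

Hence the maps (6.1) define a birational symplectomorphism over a nonprincipal ultraproduct of the fields $K_p$. This field has characteristic zero and contains $\overline{\mathbb Q}$, and both parameters have Galois group $W$.

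By Theorem 2 there is an automorphism $A$ of the root system such that, for infinitely many $p$,

$$\lambda'^p-\lambda'=A(\lambda^p-\lambda).$$

For such $p$ we get $\lambda'=A\lambda+\mu$ with $\mu\in\mathfrak h^*(\mathbb F_p)$. All Galois conjugates $Aw\lambda+\mu$ lie in $W\lambda'$, and $\lambda$ is generic. So $\mu$ is $W$-invariant and hence zero.

Thus $\tau$ and $A$ agree modulo $p$, contrary to the choice of units. Since automorphisms of the root system act on $K$ through symmetries of the Dynkin diagram, Theorem 1 is proved. ∎

## 7. Conclusions

The action of outer automorphisms on the Casimir elements is now determined for every simple Lie algebra, in both the classical and the quantum case. For $sl(N)$ the Casimirs can be changed by any birational transformation. For the other algebras they cannot be shifted or rescaled, apart from the action of diagram symmetries.

The obstruction depends on the Weyl group monodromy. Once the eigenvalues $\lambda$ are adjoined to the ground field, the reduction of Section 2 makes all regular semisimple orbits birationally symplectomorphic, as in [18].

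We have not described the automorphisms that fix $K$ pointwise. Nor have we treated maps that exist only at special values of the Casimirs, such as the multiplicative automorphism of [1]. The classification of admissible projections of loop algebras, also posed in [1], is not addressed here.

## References

1. A. V. Tsiganov, *Automorphisms of sl(2) and dynamical r-matrices*, arXiv preprint, October 1996.
2. I. M. Gelfand, A. A. Kirillov, *Sur les corps liés aux algèbres enveloppantes des algèbres de Lie*, Publ. Math. IHÉS 31 (1966).
3. P. Polo, *Diagrammes de Dynkin et algèbres enveloppantes d'algèbres de Lie semi-simples*, Ann. Sci. ENS 31 (1998), 631–657.
4. A. Premet, *Modular Lie algebras and the Gelfand–Kirillov conjecture*, Invent. Math. 181 (2010).
5. J.-L. Colliot-Thélène, B. Kunyavskiĭ, V. L. Popov, Z. Reichstein, *Is the function field of a reductive Lie algebra purely transcendental over the field of invariants for the adjoint action?*, Compositio Math. 147 (2011).
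6. B. Gavrish, *The Gelfand–Kirillov problem for reductive Lie algebras*, arXiv:2612.49999.
7. H. Huang, X. Tang, X. Wang, J. J. Zhang, *Poisson valuations*, arXiv preprint, 2023.
8. Yu. I. Manin, *Cubic Forms*, North-Holland, 1974.
9. A. Belov-Kanel, M. Kontsevich, *Automorphisms of the Weyl algebra*, Lett. Math. Phys. 74 (2005).
10. A. Tikaradze, *On automorphisms of enveloping algebras*, arXiv:1705.08035.
11. F. Bruhat, J. Tits, *Groupes réductifs sur un corps local* I, II, Publ. Math. IHÉS 41 (1972), 60 (1984).
12. J.-L. Colliot-Thélène, A. N. Skorobogatov, *The Brauer–Grothendieck Group*, Springer, 2021.
13. W. L. Gan, V. Ginzburg, *Quantization of Slodowy slices*, Int. Math. Res. Not. (2002).
14. P. Slodowy, *Simple Singularities and Simple Algebraic Groups*, Lecture Notes in Math. 815, 1980; *Four Lectures on Simple Groups and Singularities*, Utrecht, 1980.
15. J. W. S. Cassels, *An embedding theorem for fields*, Bull. Austral. Math. Soc. 14 (1976).
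16. F. D. Veldkamp, *The center of the universal enveloping algebra of a Lie algebra in characteristic p*, Ann. Sci. ENS 5 (1972).
17. R. Tange, *The Zassenhaus variety of a reductive Lie algebra in positive characteristic*, arXiv:0811.4568.
18. I. M. Gelfand, A. A. Kirillov, *The structure of the Lie field connected with a split semisimple Lie algebra*, Funct. Anal. Appl. 3 (1969).
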